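\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\s}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\e}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\numberwithin{equation}{section}

\begin{document}

\title[The Calabi--Cheng--Yau theorem for $\sigma_k$ curvature]
{The Calabi--Cheng--Yau theorem for $\sigma_k$ curvature in Minkowski space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Bernstein problem for admissible solutions of $\s_k=0$ in Minkowski space $\R^{n,1}$, for all $n$ and $k$. Every entire, spacelike, admissible hypersurface with vanishing $\s_k$ curvature is convex and splits off a factor $\R^{n-k+1}$. We assume neither completeness nor any bound on the Gauss map or on the curvature. The case $k=1$ is the theorem of Calabi and Cheng--Yau. For $k=2$ the splitting holds even without admissibility: a smooth entire or complete spacelike hypersurface with zero scalar curvature is a cylinder over a plane curve. The classification extends to the boundary of any symmetric convex cone containing the positive cone, and to Euclidean graphs with bounded gradient.
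\end{abstract}

\maketitle

\section{Introduction}

Throughout, $n\geq2$ and $\R^{n,1}$ denotes $\R^{n+1}$ equipped with the metric
\[ds^2=dx_1^2+\cdots+dx_n^2-dx_{n+1}^2.\]
An \emph{entire spacelike hypersurface} is a graph $\M_u=\{(x,u(x))\mid x\in\R^n\}$ with $|Du|<1$ at each point. Its $\s_k$ curvature is the $k$-th elementary symmetric polynomial of its principal curvatures $\ka[\M_u]=(\ka_1,\dots,\ka_n)$. We call $\M_u$ \emph{admissible} if $\ka[\M_u]$ lies everywhere in the closed G{\aa}rding cone
\[\overline\Gamma_k=\{\lambda\in\R^n\mid \s_1(\lambda)\geq0,\dots,\s_k(\lambda)\geq0\}.\]

The study of entire hypersurfaces with constant curvature began with a rigidity theorem. Calabi \cite{Cal} for $n\leq4$, and Cheng--Yau \cite{CY} for all $n$, proved that hyperplanes are the only entire spacelike solutions of $\s_1=0$. For positive constants, in contrast, solutions are abundant. Those with constant mean curvature were constructed by Treibergs \cite{Tre} and Choi--Treibergs \cite{CT}, and classified by Bonsante--Seppi--Smillie \cite{BSS}. Bayard--Seppi \cite{BaS} found solutions of $\s_2=c>0$ in every regular domain other than a wedge. For general $k$, Wang--Xiao \cite{WX,WX2} constructed strictly convex solutions of $\s_k=c>0$ with prescribed lightlike directions and data at infinity. In \cite{WX} they also proved a rigidity statement: there is no such convex solution with $\sup|Du|<1$.

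These works concern positive constants, and leave the question with which the subject started: what are the entire solutions of
\begin{equation}\label{main}
\s_k(\ka[\M_u])=0\,?
\end{equation}
For $k\geq2$ they need not be hyperplanes, since every spacelike function of $k-1$ variables solves \eqref{main}. When $k=n$ the equation is $\det D^2u=0$. This is the setting of the cylinder theorem of Hartman--Nirenberg \cite{HN} for $n=2$, and an admissible solution is convex by definition. Recently, Dinew--Guo--Jiao \cite{DGJ} showed that a convex solution for $k=n$ is affine if its mean curvature decays at infinity, and they raised the rigidity problem for \eqref{main} with general $k$ under that decay condition. To our knowledge, no classification was known for any $1<k<n$, even for complete hypersurfaces with zero scalar curvature in $\R^{3,1}$.

\subsection{Main results}
We say that $u$, or $\M_u$, is an \emph{$m$-cylinder} if $Du(\R^n)$ lies in an affine subspace of dimension $m$. Equivalently, $u$ is the sum of a linear function and a function of $m$ linear coordinates. For a spacelike graph this means that, after a Lorentz transformation,
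\[\M_u=\M^m\times\R^{n-m}\subset\R^{m,1}\times\R^{n-m}.\]
A $0$-cylinder is a hyperplane.

\begin{theo}\label{th1}
Let $1\leq k\leq n$. An entire spacelike hypersurface of class $C^2$ is an admissible solution of \eqref{main} if and only if it is a convex $(k-1)$-cylinder.
\end{theo}

In particular, the asymptotic cones treated in \cite{WX}, whose Gauss images have interior, do not occur for the constant zero.

The scalar curvature of a spacelike hypersurface is $-2\s_2$. For this equation we obtain a classification with no side condition.

\begin{theo}\label{th2}
Let $\M\subset\R^{n,1}$ be a smooth, connected, spacelike hypersurface which is entire or complete.
\begin{enumerate}
\item If $\M$ has zero scalar curvature, then it is a cylinder over a spacelike curve in $\R^{1,1}$. In particular, $\M$ is flat.
\item If $n\geq3$, the scalar curvature is nonpositive and $\s_3=0$, then $\M$ is a $2$-cylinder.
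\end{enumerate}
\end{theo}

For $k\geq3$ some sign condition is necessary; see Remark \ref{example}. Part (2) of the next corollary answers the question of \cite{DGJ} for spacelike admissible graphs, and for all smooth spacelike graphs when $k=2$.

\begin{coro}\label{cor}
{\rm(1)} A smooth complete spacelike hypersurface with zero scalar curvature in a flat Lorentzian manifold is flat.

{\rm(2)} Let $\M_u$ be an entire admissible $C^2$ solution of \eqref{main}, or an entire hypersurface as in Theorem \ref{th2}. If its mean curvature tends to zero as $|x|\to\infty$, then $\M_u$ is a hyperplane.
\end{coro}

Theorem \ref{th1} holds for all the cones of Caffarelli--Nirenberg--Spruck \cite{CNS}. Let $\Gamma\subsetneq\R^n$ be an open, symmetric, convex cone containing the positive cone $\Gamma_n$. Write $\one_m=(1,\dots,1,0,\dots,0)$, with $m$ ones, and put
\[d(\Gamma)=\max\{m\mid \one_m\notin\Gamma\}\in\{0,\dots,n-1\}.\]
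Thus $d(\Gamma_k)=k-1$.

\begin{theo}\label{th3}
An entire spacelike hypersurface of class $C^3$ satisfies $\ka[\M_u]\in\p\Gamma$ everywhere if and only if it is a convex $d(\Gamma)$-cylinder.
\end{theo}

No regularity of $\p\Gamma$ is required. For example, if the sum of the $p$ smallest principal curvatures vanishes, then $\M_u$ is a convex $(n-p)$-cylinder. If $\s_1(\ka)=\theta|\ka|$ for a constant $0\leq\theta<1$, then $\M_u$ is a hyperplane.

The main step is the following theorem, which also covers positive constants. Both conclusions are immediate for convex hypersurfaces, and the second underlies the description of the Gauss map image in \cite{CT} and \cite[Section 3]{WX}. Here convexity is not assumed.

\begin{theo}\label{th4}
Let $\M_u$ be an entire, spacelike, admissible hypersurface of class $C^2$ with constant $\s_k$ curvature $c\geq0$, and let $\nu$ be its future unit normal. Then
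\[\ip{q-p}{\nu(p)}\leq16n\,\ip{q-p}{q-p}^{1/2}\quad\text{for all }p,q\in\M_u,\]
and
\[\lim_{R\to\infty}\frac{u(Rx)}R=\sup_{y\in\R^n}Du(y)\cdot x\quad\text{for all }x\in\R^n.\]
\end{theo}

Finally, the method extends Moser's theorem \cite{Mos} that an entire minimal graph with bounded gradient is a hyperplane.

\begin{theo}\label{th5}
Let $u\in C^3(\R^n)$ have bounded gradient. Suppose that the principal curvatures of its graph in Euclidean space $\R^{n+1}$ lie in $\p\Gamma$ everywhere, or that the eigenvalues of $D^2u$ do. Then $u$ is a convex $d(\Gamma)$-cylinder. Moreover, every smooth entire graph in $\R^{n+1}$ with bounded gradient and zero scalar curvature is a $1$-cylinder.
\end{theo}

The statement about $D^2u$ should be compared with the Liouville theorems of Dinew--Ko{\l}odziej \cite{DK} and Sz\'ekelyhidi \cite{Sze}. They treat weak solutions of complex Hessian equations, but assume that $u$ itself is bounded, which excludes the cylinders.

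\subsection{Idea of the proof}
Cheng and Yau first prove a gradient estimate, which gives completeness, and then apply Simons' identity. Neither step survives for $k\geq2$. The cylinders show that solutions may be incomplete and that their curvature satisfies no a priori bound. Moreover, the linearized operator may vanish.

We differentiate the equation only once, and prove only estimates that every convex hypersurface satisfies. What makes this possible is that the linearized operator is nondegenerate in each principal direction of \emph{negative} curvature. Korevaar \cite{Kor} based his interior gradient estimate on this property; see also \cite{LT}, and the recent Lorentzian gradient estimate of Shi--Zhang \cite{SZ} for $\s_k=u^p$. As in those works, we choose test functions whose critical points must carry a negative principal curvature.

Let $G$ be the closed convex hull of the Gauss map image in the Klein model. We show that the blowdown of $u$ is the support function of $G$, by examining the exposed points of $G$. Exposed points on the ideal boundary are handled by a one-sided form of the Cheng--Yau gradient estimate, with their Lorentzian distance as a cutoff. For an exposed point in the open ball we prove a Harnack inequality along rays. It says that if the slope of $u$ in some direction is almost maximal at one point, then its average slope stays almost maximal along the whole ray from that point.

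Once the blowdown is known, the equation forces $\dim G\leq k-1$, since otherwise a strict subsolution would touch the blowdown from below at its vertex. This gives the splitting, and convexity follows algebraically. For Theorem \ref{th2} we cut the hypersurface along its totally geodesic points and extend each piece to an entire admissible solution. The use of Sard's theorem at such points goes back to Sacksteder \cite{Sac} and Huang--Wu \cite{HW}.

\subsection{Outline}
Section \ref{pre} collects the formulas and the algebraic facts we need. The two estimates are proved in Sections \ref{grad} and \ref{harn}. In Section \ref{gm} we identify the blowdown and prove Theorems \ref{th1}, \ref{th3} and \ref{th4}. Section \ref{sign} contains the proofs of Theorem \ref{th2} and Corollary \ref{cor}, and Section \ref{euc} that of Theorem \ref{th5}.

\section{Preliminaries}\label{pre}

We write $\ip\cdot\cdot$ for the Minkowski product and a dot for the Euclidean one.

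\subsection{Vertical graphs in $\R^{n,1}$}
Let $\E=(0,\dots,0,1)$ and let $X$ be the position vector of $\M_u$. The future unit normal is
\[\nu=W(Du,1),\qquad W=-\ip\E\nu=(1-|Du|^2)^{-1/2}.\]
The principal curvatures are the eigenvalues of
\begin{equation}\label{matrix}
\A[u]=B(Du)\,D^2u\,B(Du),\qquad B(\xi)=(1-|\xi|^2)^{-1/4}(I-\xi\otimes\xi)^{-1/2}.
\end{equation}
In a local orthonormal frame $\tau_1,\dots,\tau_n$, the shape operator $A=(h_{ij})$ satisfies
\begin{equation}\label{gauss}
X_{ij}=h_{ij}\nu,\qquad \nu_i=h_{ij}\tau_j,\qquad h_{ijl}=h_{ilj},
\end{equation}
the last identity holding where $u$ is $C^3$. The tangential part of a vector $P$ is $P^T=P+\ip P\nu\nu$. In particular, $|\E^T|^2=W^2-1=W^2|Du|^2$.

An entire spacelike hypersurface meets every timelike line exactly once, so it remains an entire spacelike graph after a Lorentz transformation. A connected complete spacelike hypersurface is entire: its projection to $\R^n$ does not decrease lengths, and is therefore a covering.

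\subsection{The Gauss map and the blowdown}
In the Klein model of hyperbolic space the Gauss map is $x\mapsto Du(x)$. We set
\[G=\text{the closed convex hull of }Du(\R^n),\qquad V_G(x)=\max_{\xi\in G}\xi\cdot x,\]
and
\[u_R(x)=\frac{u(Rx)-u(0)}{R}.\]
The mean value theorem gives $u_R\leq V_G$. The closed convex cone generated by the normals of $\M_u$ is
\[\mathcal C=\{t(\xi,1)\mid \xi\in G,\ t\geq0\}.\]
A time-orientation preserving Lorentz transformation carries $\mathcal C$ to the corresponding cone of the transformed graph.

\subsection{Symmetric convex cones}
Let $\Gamma$ be as in the introduction and put $d=d(\Gamma)$. Then $\Gamma+\overline\Gamma_n\subset\Gamma$. The dual cone
\[\Gamma^*=\{N\in\R^n\mid N\cdot\lambda\geq0\text{ for all }\lambda\in\Gamma\}\]
is symmetric, and its elements have nonnegative entries. For each $\lambda\in\p\Gamma$ there is a nonzero $N\in\Gamma^*$ with $N\cdot\lambda=0$. The next lemma is a form of the partial uniform ellipticity studied by Yuan \cite{Yuan}; we include the proof.

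\begin{lemm}\label{cone}
{\rm(1)} If $\lambda\in\overline\Gamma$ has a negative entry, then it has at least $d+1$ positive entries.

{\rm(2)} There is $\delta=\delta(\Gamma)\in(0,1]$ such that for every $\lambda\in\p\Gamma$ one can find $N\in\Gamma^*$ with $\sum N_i=1$, $N\cdot\lambda=0$, and $N_i\geq\delta$ whenever $\lambda_i<0$.
\end{lemm}

\begin{proof}
(1) Since $\one_d\in\p\Gamma$, some nonzero $N\in\Gamma^*$ vanishes in the first $d$ slots. Suppose that $\lambda$ has a negative entry and at most $d$ positive ones. Permute $\lambda$ so that its positive entries are among the first $d$, and a negative entry occupies a slot where $N_i>0$. Then $N\cdot\lambda<0$, a contradiction.

(2) Assume $\lambda_1\leq\dots\leq\lambda_n$, and take $N\in\Gamma^*$ with $\sum N_i=1$ and $N\cdot\lambda=0$. The decreasing rearrangement of $N$ lies in $\Gamma^*$, and passing to it does not increase $N\cdot\lambda$. So we may assume $N_1\geq\dots\geq N_n$.

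Since $\Gamma$ is open and contains $\one_{d+1}$, it contains $(-\e,\dots,-\e,1,\dots,1)$, with $d+1$ ones, for some $\e=\e(\Gamma)>0$. Hence
\[(d+1)N_{n-d}\geq\sum_{j\geq n-d}N_j\geq\e\sum_{j<n-d}N_j,\]
which gives $N_{n-d}\geq\delta:=\e/((1+\e)(d+1))$. By (1), $\lambda_i<0$ implies $i<n-d$.
\end{proof}

\subsection{The linearized operator}
Our estimates use the equation only through the following property.

\begin{defi}
Let $0<\delta\leq1$. A spacelike hypersurface of class $C^2$ satisfies \emph{condition $(S_\delta)$} if the following holds at each point $p$ where some principal curvature is negative. The hypersurface is $C^3$ near $p$, and for every orthonormal basis of principal directions at $p$ there are numbers $F^1,\dots,F^n\geq0$ such that
\begin{gather}
\sum_iF^i=1,\qquad F^i\geq\delta\ \text{ whenever }\ka_i<0,\label{S1}\\
H_F:=\sum_iF^i\ka_i\geq0,\qquad \sum_iF^ih_{iil}=0\ \text{ for all }l.\label{S2}
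\end{gather}
\end{defi}

This condition is invariant under translations, dilations, and Lorentz transformations that preserve the time orientation.

\begin{lemm}\label{structure}
{\rm(1)} A $C^3$ spacelike hypersurface with $\ka\in\p\Gamma$ satisfies $(S_\delta)$ with $\delta=\delta(\Gamma)$ and $H_F=0$.

{\rm(2)} An admissible $C^2$ spacelike hypersurface with constant $\s_k$ curvature $c\geq0$ satisfies $(S_{1/n})$.
\end{lemm}

\begin{proof}
(1) Let $F^i=N_i$, where $N$ is given by Lemma \ref{cone} for $\lambda=\ka(p)$. Extend the basis to an orthonormal frame whose covariant derivatives vanish at $p$. The diagonal of a symmetric matrix is a convex combination of permutations of its eigenvalues, so $(h_{11},\dots,h_{nn})\in\overline\Gamma$ near $p$. Thus $\sum F^ih_{ii}$ is nonnegative and vanishes at $p$. Its gradient at $p$ is zero, which gives \eqref{S2}.

(2) Suppose $\ka=\ka(p)$ has a negative entry. By Lemma \ref{cone} it has at least $k$ positive entries, so $k<n$. Let $(\ka|i)\in\R^{n-1}$ be $\ka$ with its $i$-th entry removed. We claim that $\s_{k-1}(\ka|i)>0$ for every $i$.

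This is clear for $k=1$. For $k\geq2$, recall that $\lambda=(\ka|i)$ lies in $\overline\Gamma_{k-1}$. If $\s_{k-1}(\lambda)=0$, then $\s_k(\lambda)=\s_k(\ka)\geq0$, so $\lambda\in\overline\Gamma_k$. Maclaurin's inequality now gives $\s_k(\lambda)=0$. Thus the $(n-1-k)$-th derivative of the real-rooted polynomial $\prod_j(t+\lambda_j)$ has a multiple root at $0$. By Rolle's theorem, the polynomial itself vanishes at $0$ to order at least $n+1-k$. Then $\lambda$ has at most $k-2$ nonzero entries and $\ka$ has at most $k-1$, a contradiction.

By the claim, the equation $\s_k(\A[u])=c$ is elliptic with respect to $u$ near $p$. Hence $u$ is smooth there, by \cite[Lemma 17.16]{GT}. Put
\[F^i=\frac{\s_{k-1}(\ka|i)}{\sum_j\s_{k-1}(\ka|j)}=\frac{\s_{k-1}(\ka|i)}{(n-k+1)\s_{k-1}(\ka)}.\]
Euler's identity and differentiation of the equation give \eqref{S2}. If $\ka_i<0$, then
\[\s_{k-1}(\ka)=\s_{k-1}(\ka|i)+\ka_i\s_{k-2}(\ka|i)\leq\s_{k-1}(\ka|i),\]
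with the convention $\s_{-1}=0$. Therefore $F^i\geq1/n$.
\end{proof}

At a point as in the definition, we write
\[Lf=\sum_iF^if_{ii},\qquad |\nabla f|_F^2=\sum_iF^if_i^2,\qquad Q=\sum_iF^i\ka_i^2,\]
where subscripts denote covariant derivatives. By \eqref{gauss} and \eqref{S2},
\[LX=H_F\nu,\qquad L\nu=Q\nu.\]
Consequently, for a constant vector $P$, the function $\mu=-\ip P\nu$ satisfies
\begin{equation}\label{jacobi}
\nabla\mu=-AP^T,\qquad L\mu=Q\mu.
\end{equation}
For a fixed point $q$, put $Y=X-q$, $z=\ip YY$ and $s=-\ip Y\nu$. Then
\begin{gather}
|Y^T|^2=z+s^2,\qquad \nabla z=2Y^T,\qquad\nabla s=-AY^T,\label{first}\\
Lz=2-2sH_F,\qquad Ls=Qs-H_F.\label{second}
\end{gather}
The first order identities in \eqref{jacobi} and \eqref{first} hold at every point of a $C^2$ hypersurface.

\section{A one-sided gradient estimate}\label{grad}

\begin{prop}\label{onesided}
Let $\M_u$ be an entire spacelike hypersurface satisfying $(S_\delta)$. Then
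\begin{equation}\label{os1}
\ip{q-p}{\nu(p)}\leq\frac{16}\delta\ip{q-p}{q-p}^{1/2}\quad\text{for all }p,q\in\M_u.
\end{equation}
In particular, for all $x,x_0\in\R^n$,
\begin{equation}\label{os2}
u(x)\geq u(x_0)+Du(x_0)\cdot(x-x_0)-\frac{16}{\delta}\sqrt{1-|Du(x_0)|^2}\;|x-x_0|.
\end{equation}
\end{prop}

\begin{proof}
Translate $q$ to the origin. We must show $s\leq16\delta^{-1}\sqrt z$. The function $z=|x|^2-u^2$ is positive away from $q$. It is also proper. Indeed, $|u|\leq1-\e$ on the unit sphere for some $\e\in(0,1)$, so for $|x|\geq1$ we have $|u|\leq|x|-\e$ and $z\geq\e|x|$.

Fix $p$ with $s(p)>0$, and set
\[\beta=4/\delta,\qquad R^2=2\beta z(p),\qquad \rho=R^2-z.\]
On the compact set $\{\rho\geq0\}$, the function $s\rho^\beta$ attains a positive maximum at a point $\bar p$. We claim that
\begin{equation}\label{claim}
s(\bar p)^2\leq8R^2/\delta.
\end{equation}

Suppose not. All computations below are at $\bar p$. By \eqref{first}, $Y^T\neq0$, and the vanishing of the gradient gives
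\[AY^T=-aY^T,\qquad a=\frac{2\beta s}{\rho}>0.\]
Choose a principal basis with $\tau_1=Y^T/|Y^T|$. Then $\ka_1=-a$, so $(S_\delta)$ applies and $F^1\geq\delta$. By \eqref{first} and \eqref{second},
\begin{align*}
L\log s&=Q-\frac{H_F}s-F^1a^2\Big(1+\frac z{s^2}\Big),\\
\beta L\log\rho&=-\frac{2\beta}\rho+aH_F-\frac1\beta F^1a^2\Big(1+\frac z{s^2}\Big).
\end{align*}
The sum of these two expressions is nonpositive. Since \eqref{claim} fails, we have $z/s^2\leq\delta/8$ and $as\geq1$. Thus $H_F(a-1/s)\geq0$ and
\[\Big(1+\frac1\beta\Big)\Big(1+\frac z{s^2}\Big)\leq\Big(1+\frac\delta4\Big)\Big(1+\frac\delta8\Big)\leq1+\frac\delta2.\]
We obtain
\begin{equation}\label{os3}
Q\leq\Big(1+\frac\delta2\Big)F^1a^2+\frac{2\beta}\rho.
\end{equation}

On the other hand, $\sum_{i\geq2}F^i\ka_i=H_F+F^1a\geq F^1a$ and $\sum_{i\geq2}F^i\leq1$. The Cauchy--Schwarz inequality yields
\[Q\geq F^1a^2+(F^1a)^2\geq(1+\delta)F^1a^2.\]
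Together with \eqref{os3}, this gives $\delta^2a^2/2\leq2\beta/\rho$, that is, $s^2\leq\rho/(4\delta)$. This contradicts our assumption and proves \eqref{claim}.

By Bernoulli's inequality,
\[\rho(p)^\beta=R^{2\beta}\Big(1-\frac1{2\beta}\Big)^\beta\geq\frac12R^{2\beta}.\]
Hence $s(p)\leq2s(\bar p)\leq2\sqrt{8/\delta}\,R=16\delta^{-1}\sqrt{z(p)}$, which is \eqref{os1}. Taking $p=(x_0,u(x_0))$ and $q=(x,u(x))$, and using $\ip{q-p}{q-p}\leq|x-x_0|^2$, we get \eqref{os2}.
\end{proof}

\section{A Harnack inequality along rays}\label{harn}

Let $e_1$ be the first coordinate vector of $\R^n$. The next proposition bounds the nonnegative function $-\p_1u$ from below at the origin, in terms of its average over the segment $[0,e_1]$.

\begin{prop}\label{harnack}
Let $\M_u$ be an entire spacelike hypersurface satisfying $(S_\delta)$, with $\p_1u\leq0$. Let $0<b<1/4$ and $0<m_0\leq b/6$, and assume that
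\begin{equation}\label{h0}
|Du|\leq b/6\quad\text{wherever}\quad\p_1u\geq-m_0.
\end{equation}
If $u(e_1)\leq u(0)-4b$, then
\[-\p_1u(0)\geq m_0\,(b/6)^{1/\gamma},\qquad\text{where }\gamma=\delta b^3/1200.\]
\end{prop}

\begin{proof}
We may assume $u(0)=0$. Write $x=(t,y)\in\R\times\R^{n-1}$ and $t_-=\max\{-t,0\}$.

\emph{Step 1. The cutoff.} On $D=\{|t|\leq1,\ |y|\leq1\}$ define the $C^2$ functions
\[\chi=b(1+t)-\frac1b\big(|y|^2+t_-^3\big),\qquad \eta=u+\chi.\]
On the face $t=1$ we have $u\leq-4b+|y|$, so
\[\eta\leq-2b+|y|-|y|^2/b\leq-2b+b/4<0.\]
On the rest of $\p D$ we have $\eta\leq2+2b-1/b<0$. Moreover, $\eta(0)=b$, and in $D$
\begin{equation}\label{h1}
\eta\leq3,\qquad \p_1\chi\geq b,\qquad |D\chi|,\,|D\eta|\leq6/b,\qquad D^2\chi\geq-(6/b)I.
\end{equation}

\emph{Step 2. The test function.} For $\e>0$ set
\[m=\e-\p_1u>0,\qquad P=(e_1,\e),\qquad \mu=-\ip P\nu=mW.\]
We will show that
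\begin{equation}\label{h2}
m(0)\geq m_0(b/6)^{1/\gamma}.
\end{equation}
The proposition then follows by letting $\e\to0$.

We may assume $m(0)\leq m_0$, so that the compact set
\[D'=\{x\in D\mid\eta\geq0,\ m\leq m_0\}\]
contains the origin. By \eqref{h0}, on $D'$ we have $|Du|\leq b/6<1/24$ and $W^2\leq2$. Let $\bar x$ be a maximum point on $D'$ of
\[\Phi=\eta\,\mu^{-\gamma}W^{2\gamma}=\eta\,m^{-\gamma}W^\gamma.\]
If $m(\bar x)=m_0$, then
\[b\,m(0)^{-\gamma}\leq\Phi(0)\leq\Phi(\bar x)\leq6m_0^{-\gamma},\]
which is \eqref{h2}. It remains to exclude $m(\bar x)<m_0$. In that case $\bar x$ is an interior point of $D'$, because $\eta(\bar x)>0$. From now on we regard all functions as defined on $\M_u$ and compute at the point over $\bar x$.

\emph{Step 3. The first derivatives.} Since $\nabla\Phi=0$, \eqref{jacobi} gives
\begin{equation}\label{h3}
\frac{\nabla\eta}\eta=\gamma\frac{\nabla\mu}\mu-2\gamma\frac{\nabla W}W=-\frac\gamma\mu AZ,\qquad Z=(P-2m\E)^T.
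\end{equation}
We have $\ip{P-2m\E}\nu=mW$. So the projection of $Z$ to $\R^n$ is
\[\zeta=e_1+mW^2Du,\]
and $|Z|\leq|\zeta|\leq2$. By \eqref{h1}, $|D\eta||Du|\leq1$, and hence
\[\ip{\nabla\eta}Z=D\eta\cdot\zeta\geq b+\p_1u-2m\geq b-3m\geq b/2.\]
In a principal basis, \eqref{h3} shows that $\eta_iZ_i=-(\gamma\eta/\mu)\ka_iZ_i^2$. This is nonpositive when $\ka_i\geq0$. Therefore
\[\frac b2\leq\sum_{\ka_i<0}\eta_iZ_i\leq2\Big(\sum_{\ka_i<0}\eta_i^2\Big)^{1/2}.\]
In particular, some principal curvature is negative. So $(S_\delta)$ applies, and \eqref{S1} gives
\begin{equation}\label{h4}
|\nabla\eta|_F^2\geq\delta b^2/16.
\end{equation}

\emph{Step 4. The second derivatives.} The function $\eta$ is the restriction of $x_{n+1}+\chi(x)$ to $\M_u$. Let $\bar\tau_i$ be the projection of $\tau_i$ to $\R^n$. Then $|\bar\tau_i|^2=1+\ip{\tau_i}\E^2\leq W^2\leq2$. The Gauss formula, $H_F\geq0$ and $|D\chi||Du|\leq1$ give
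\begin{equation}\label{h5}
L\eta=\sum_iF^iD^2\chi(\bar\tau_i,\bar\tau_i)+H_FW(1+D\chi\cdot Du)\geq-12/b.
\end{equation}
By \eqref{jacobi},
\[0\geq L\log\Phi=\frac{L\eta}\eta-\frac{|\nabla\eta|_F^2}{\eta^2}+\gamma Q+\gamma\frac{|\nabla\mu|_F^2}{\mu^2}-2\gamma\frac{|\nabla W|_F^2}{W^2}.\]
The first equality in \eqref{h3} implies
\[\gamma\frac{|\nabla\mu|^2_F}{\mu^2}\geq\frac1{2\gamma}\frac{|\nabla\eta|_F^2}{\eta^2}-4\gamma\frac{|\nabla W|_F^2}{W^2}.\]
Also $|\nabla W|_F^2\leq Q|\E^T|^2=QW^2|Du|^2$. Combining these, we find
\[0\geq\frac{L\eta}\eta+\Big(\frac1{2\gamma}-1\Big)\frac{|\nabla\eta|_F^2}{\eta^2}+\gamma Q\,(1-6|Du|^2).\]
The last term is nonnegative. By \eqref{h4}, \eqref{h5} and $\eta\leq3$, we conclude that
\[\frac1{2\gamma}-1\leq\frac{576}{\delta b^3}.\]
This is false, since $1/(2\gamma)=600/(\delta b^3)$ and $\delta b^3<1$.
\end{proof}

\section{The Gauss map image and the splitting theorem}\label{gm}

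\subsection{The blowdown}

\begin{prop}\label{blowdown}
Let $\M_u$ be an entire spacelike hypersurface satisfying $(S_\delta)$. Then $u_R\to V_G$ locally uniformly as $R\to\infty$.
\end{prop}

\begin{proof}
The functions $u_R$ are $1$-Lipschitz, and the convex function $V_G$ is differentiable on a dense set. So it suffices to prove $u_R(e)\to V_G(e)$ when $e\neq0$ is a point of differentiability. For such $e$, the maximum of $\xi\cdot e$ on $G$ is attained at a single point $\xi_0$. This is an extreme point of $G$, so it lies in the closure of $Du(\R^n)$.

\emph{Case 1. $|\xi_0|=1$.} By \eqref{os2}, every $\xi\in Du(\R^n)$ satisfies
\[\liminf_{R\to\infty}u_R(e)\geq\xi\cdot e-16\delta^{-1}\sqrt{1-|\xi|^2}\,|e|.\]
Letting $\xi\to\xi_0$ and recalling $u_R\leq V_G$, we get $u_R(e)\to V_G(e)$.

\emph{Case 2. $|\xi_0|<1$.} Put $P_0=(e,\xi_0\cdot e)$. Then $\ip{P_0}\cdot\leq0$ on $\mathcal C$, with equality exactly on the ray through the timelike vector $(\xi_0,1)$. Since $u$ is $1$-Lipschitz, the assertion to be proved is equivalent to
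\[\operatorname{dist}(RP_0,\M_u)=o(R),\]
where the distance is Euclidean. Both statements are invariant under time-orientation preserving Lorentz transformations and under positive rescaling of $P_0$. We may therefore assume $\xi_0=0$ and $e=e_1$. Then
\begin{equation}\label{b1}
\sup\p_1u=0,\qquad G\cap\{\xi\mid\xi\cdot e_1\geq0\}=\{0\},
\end{equation}
and we must show $u_R(e_1)\to0$.

If this fails, there are $b\in(0,1/4)$ and $R_j\to\infty$ with $u_{R_j}(e_1)\leq-5b$. By \eqref{b1} and the compactness of $G$, condition \eqref{h0} holds for some $m_0\in(0,b/6]$. Fix any $x_0\in\R^n$ and let
\[v(x)=\frac{u(x_0+R_jx)-u(x_0)}{R_j}.\]
The graph of $v$ satisfies $(S_\delta)$, and $Dv(\R^n)=Du(\R^n)$. For large $j$,
\[v(e_1)\leq-5b+2|x_0|/R_j\leq-4b.\]
Proposition \ref{harnack} gives
\[\p_1u(x_0)=\p_1v(0)\leq-m_0(b/6)^{1/\gamma}.\]
The right side is negative and independent of $x_0$, contradicting \eqref{b1}.
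\end{proof}

\begin{proof}[Proof of Theorem \ref{th4}]
Apply Lemma \ref{structure}(2), Proposition \ref{onesided} and Proposition \ref{blowdown}.
\end{proof}

\subsection{The dimension of the Gauss map image}

\begin{lemm}\label{split}
Let $\M_u$ be an entire spacelike $C^2$ hypersurface with $\ka[\M_u]\in\p\Gamma$. If $u_R\to V_G$ locally uniformly, then $\dim G\leq d(\Gamma)$ and $u$ is convex.
\end{lemm}

\begin{proof}
Suppose $\dim G>d=d(\Gamma)$. Let $\xi_0$ be a point in the relative interior of $G$. Since $\dim G\geq1$ and the unit ball is strictly convex, $|\xi_0|<1$. Let $\Pi$ be the orthogonal projection onto the span of $G-\xi_0$. For some $r>0$,
\[V_G(x)\geq\xi_0\cdot x+r|\Pi x|\quad\text{for all }x.\]
The matrix $B(\xi_0)\Pi B(\xi_0)$, with $B$ as in \eqref{matrix}, is positive semidefinite of rank at least $d+1$. Its eigenvalues therefore lie in $\Gamma$. Since $\Gamma$ is open, we can fix $\e>0$ such that the eigenvalues of $B(\xi)(\Pi-\e I)B(\xi)$ lie in $\Gamma$ for all $\xi$ near $\xi_0$. Set
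\[\psi(x)=\xi_0\cdot x+\tfrac12|\Pi x|^2-\tfrac\e2|x|^2.\]
Then $V_G-\psi\geq\e|x|^2/2$ for $|x|\leq r$, with equality at $0$. Hence, for large $R$, the function $u_R-\psi$ has a local minimum at a point $x_R$, with $x_R\to0$. At this point
\[Du_R=D\psi\to\xi_0,\qquad D^2u_R\geq\Pi-\e I.\]
Because $\Gamma+\overline\Gamma_n\subset\Gamma$, the eigenvalues of $\A[u_R](x_R)$ lie in $\Gamma$ for large $R$. But $\A[u_R](x_R)=R\,\A[u](Rx_R)$ has eigenvalues in $\p\Gamma$. This contradiction proves $\dim G\leq d$.

It follows that $D^2u$ has rank at most $d$ everywhere, so at most $d$ principal curvatures are nonzero. By Lemma \ref{cone}(1), none is negative. Thus $u$ is convex.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th1} and \ref{th3}]
An admissible solution of \eqref{main} is a hypersurface with $\ka\in\p\Gamma_k$, and $d(\Gamma_k)=k-1$. In both theorems, Lemma \ref{structure}, Proposition \ref{blowdown} and Lemma \ref{split} show that a solution is a convex $d$-cylinder.

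Conversely, the principal curvatures of a convex $d$-cylinder are nonnegative and at most $d$ of them are nonzero. Such a vector lies in $\overline\Gamma$. It does not lie in $\Gamma$, since $\one_d\notin\Gamma$.
\end{proof}

\begin{rmk}
The bound on $\dim G$ in Lemma \ref{split} does not use the convexity of $\Gamma$. Let $f\in C^1(\R^n\setminus\{0\})$ be symmetric and positively homogeneous of degree one, with $f(0)=0$ and with partial derivatives $f_i$ between two positive constants. A $C^3$ spacelike solution of $f(\ka)=0$ satisfies $(S_\delta)$, with $F^i=f_i/\sum_jf_j$. The cone $\{f>0\}$ contains $\one_1$, so $\dim G=0$ for an entire solution. Thus every entire solution is a hyperplane, with no concavity assumption on $f$.
\end{rmk}

\section{Hypersurfaces whose mean curvature changes sign}\label{sign}

\begin{lemm}\label{glue}
Let $u\in C^{n+1}(\R^n)$, and let $\Omega$ be a connected component of $\{D^2u\neq0\}$. There is $u^\Omega\in C^2(\R^n)$ such that $u^\Omega=u$ in $\Omega$, $D^2u^\Omega=0$ outside $\Omega$, and $Du^\Omega(\R^n)=Du(\overline\Omega)$.
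\end{lemm}

\begin{proof}
Let $f=\p_iu\in C^n(\R^n)$, and let $1_\Omega$ be the indicator function of $\Omega$. Since $df=0$ on $\p\Omega$, the form $1_\Omega\,df$ is continuous. We claim that it is closed in the sense of distributions.

Let $K$ be a closed ball. By the Morse--Sard theorem, the compact set $C=f(K\cap\p\Omega)$ has measure zero. Choose continuous functions $\chi_j:\R\to[0,1]$ which vanish near $C$ and converge to $1$ pointwise on $\R\setminus C$. Near each interior point of $K$, the form $1_\Omega\,\chi_j(f)\,df$ either vanishes or is the differential of a $C^1$ function of $f$. So it is closed. The set $\{df\neq0\}\cap f^{-1}(C)$ has measure zero, because $f$ is a submersion on $\{df\neq0\}$. Hence these forms converge to $1_\Omega\,df$ in $L^1(K)$, and the claim follows.

By the Poincar\'e lemma there are $v_i\in C^1(\R^n)$ with $\p_jv_i=1_\Omega\,\p_i\p_ju$. This matrix is symmetric, so $(v_1,\dots,v_n)=Du^\Omega$ for some $u^\Omega\in C^2(\R^n)$. Since $\Omega$ is connected, we can add an affine function to arrange $u^\Omega=u$ in $\Omega$.

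Finally, let $x\notin\overline\Omega$ and let $\bar x$ be a nearest point of $\overline\Omega$. The segment $[x,\bar x]$ misses $\Omega$, so $Du^\Omega(x)=Du(\bar x)$.
\end{proof}

\begin{prop}\label{twosided}
Let $2\leq k\leq n$, and let $\M_u$ be an entire spacelike hypersurface of class $C^{n+1}$. Suppose that at each point either $\ka$ or $-\ka$ lies in $\p\Gamma_k$. Then $\M_u$ is a $(k-1)$-cylinder.
\end{prop}

\begin{proof}
We may assume that $u$ is not affine. Since $\s_2\geq0$, we have $|\ka|\leq|\s_1|$. Thus $\s_1$ has a strict sign on each component $\Omega$ of $\{D^2u\neq0\}$. By Lemma \ref{glue}, one of $\pm u^\Omega$ is an entire, spacelike, admissible $C^2$ solution of \eqref{main}. By Theorem \ref{th1}, $u^\Omega$ is convex or concave, and the linear space
\[N_\Omega=\{y\in\R^n\mid y\cdot Du^\Omega\text{ is constant}\}\]
has dimension at least $n-k+1$. The set $\Omega=\{D^2u^\Omega\neq0\}$ is invariant under translation by $N_\Omega$.

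Let $\Omega'$ be another component and let $0\neq y\in N_\Omega$. Then $\Omega$ contains a line parallel to $y$, and $u^{\Omega'}$ is affine along that line. If a convex $C^1$ function is affine along a line, then each of its tangent planes has the same slope along that line. Hence $y\in N_{\Omega'}$.

By symmetry, $N_\Omega=N$ is independent of $\Omega$. So $D^2u\,y=0$ on all of $\R^n$ for every $y\in N$, and $Du(\R^n)$ lies in a translate of $N^\perp$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
As noted in Section \ref{pre}, $\M$ is entire. At each point, choose the sign so that $\s_1(\pm\ka)\geq0$. Then $\pm\ka\in\p\Gamma_2$ in case (1), and $\pm\ka\in\p\Gamma_3$ in case (2). Proposition \ref{twosided} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) The universal cover of each component of the hypersurface develops to a complete spacelike immersion into $\R^{n,1}$. Apply Theorem \ref{th2}.

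(2) The function $u$ is an $m$-cylinder with $m<n$. So $Du$ and $D^2u$ are constant along a family of parallel lines filling $\R^n$, and the mean curvature vanishes identically. Now apply Theorem \ref{th1} with $k=1$. The same argument applies if the mean curvature is weighted by $(1-|Du|^2)^{3/2}$, as in \cite{DGJ}.
\end{proof}

\begin{rmk}\label{example}
For $k\geq3$, the equation \eqref{main} alone does not force any splitting. Let $\phi\not\equiv0$ be smooth with compact support in the unit disc of $\R^2$, and let
\[u(x)=\e\sum_{j=2}^n\phi(x_1-3j,x_j).\]
For small $\e>0$, $u$ is spacelike. The summands have disjoint supports, so $D^2u$ has rank at most $2$, and $\s_k=0$ for all $k\geq3$. However, $y\cdot Du$ is constant only for $y=0$. We do not know whether, for $3\leq k<n$, every entire spacelike solution of \eqref{main} has a second fundamental form of rank less than $k$.
\end{rmk}

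\section{Euclidean graphs with bounded gradient}\label{euc}

\begin{proof}[Proof of Theorem \ref{th5}]
We first treat the curvature equation. Put $\omega=\sqrt{1+|Du|^2}$ and $\nu=(-Du,1)/\omega$. Then $X_{ij}=h_{ij}\nu$ and $\nu_i=-h_{ij}\tau_j$. Formula \eqref{matrix} holds with
\[B(\xi)=(1+|\xi|^2)^{-1/4}(I+\xi\otimes\xi)^{-1/2},\qquad \xi\in\R^n.\]
Lemmas \ref{structure} and \ref{split} hold with the same proofs, and $H_F=0$. So it suffices to show $u_R(e)\to V_G(e)$ for each unit vector $e$.

Rotate so that $e=e_1$. Let $M=\sup\p_1u$ and $\tilde u=u-Mx_1$. By the rescaling argument that ends the proof of Proposition \ref{blowdown}, it is enough to prove that for each $b\in(0,1/4)$,
\begin{equation}\label{e1}
\tilde u(e_1)\leq\tilde u(0)-4b\quad\Longrightarrow\quad-\p_1\tilde u(0)\geq c>0.
\end{equation}
Here and below, $c$, $C$, $C'$, $K$ and $\gamma$ depend only on $b$, $\Gamma$ and $\sup|Du|$.

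With the notation of Section \ref{harn}, let
\[\eta=\tilde u-\tilde u(0)+b(1+t)-K\big(|y|^2+t_-^3\big),\]
where $K$ is so large that $\eta<0$ on $\p D$. For $0<\e<1$, let
\[m=\e-\p_1\tilde u,\qquad P=(e_1,M+\e),\qquad\mu=P\cdot\nu=m/\omega.\]
Let $\bar x$ be a maximum point of $\eta\mu^{-\gamma}$ on $D$. It is an interior point, with $\eta(\bar x)>0$. At $\bar x$,
\[\frac{\nabla\eta}\eta=\gamma\frac{\nabla\mu}\mu=-\frac\gamma\mu AZ,\qquad Z=P-\mu\nu.\]
The projection of $Z$ to $\R^n$ is $e_1+\mu Du/\omega$. Hence $\nabla\eta\cdot Z\geq b-Cm$ and $|Z|\leq C$, with $C$ independent of $\gamma$.

Suppose $m(\bar x)\leq b/(2C)$. As in Step 3 of Proposition \ref{harnack}, some principal curvature is negative and $|\nabla\eta|_F^2\geq1/C'$. Also $\eta L\eta\geq-C'$, because $H_F=0$. Here $C'$ is independent of $\gamma$. Since now $L\mu=-Q\mu$, we get
\[0\geq L\log(\eta\mu^{-\gamma})=\frac{L\eta}\eta+\Big(\frac1\gamma-1\Big)\frac{|\nabla\eta|_F^2}{\eta^2}+\gamma Q.\]
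This is impossible if we fix $\gamma$ with $1/\gamma-1>C'^2$.

Thus $m(\bar x)>b/(2C)$, which bounds the maximum of $\eta\mu^{-\gamma}$ from above. Since $\eta(0)=b$, we obtain $m(0)\geq\mu(0)\geq c$. Letting $\e\to0$ proves \eqref{e1}.

For the equation on the eigenvalues of $D^2u$, the same proof applies with flat derivatives, $B=I$, $\mu=m$, $Z=e_1$ and $L\mu=0$.

For $\Gamma=\Gamma_k$, Lemma \ref{structure}(2) shows that $C^2$ regularity suffices in the argument above. Since Lemma \ref{glue} preserves gradient bounds, the proof of Proposition \ref{twosided} with $k=2$ gives the statement on zero scalar curvature.
\end{proof}

\end{document}
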